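\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cv}{\mathcal V}
\newcommand{\cc}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Proposition]{Remark}

\begin{document}

\title[Sharp regularity of the SRB entropy]{The sharp regularity of the SRB entropy\\ for Viana maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37C40, 37C30, 37C75, 37D25}
\keywords{SRB measures, entropy, linear response, Viana maps}

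\begin{abstract}
We determine the regularity of the SRB entropy on the open set of Viana maps, when the base map has large degree. The entropy is H\"older continuous with exponent $1/2$, and at a generic map it satisfies no H\"older condition with a larger exponent. In particular, it is generically not differentiable. We also prove that, in spite of the critical points, the SRB measure depends differentiably on the map throughout this open set, with derivative given by Ruelle's linear response formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about how fast the entropy of a chaotic system with critical points can change when the system is perturbed. The entropy in question is the one seen by Lebesgue typical orbits. Recall that an invariant probability measure $\mu$ of a smooth map $f\colon M\to M$ is a \emph{Sinai-Ruelle-Bowen (SRB) measure} if its \emph{basin}, formed by the points $z$ with
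\[
\lim_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\varphi(f^j(z))=\int\varphi\,d\mu\quad\text{for all }\varphi\in C^0(M),
\]
has positive Lebesgue measure. If every map in some family has a unique SRB measure $\mu_f$, one would like to know the regularity of the functions $f\mapsto\mu_f$ and $f\mapsto h_{\mu_f}(f)$.

For smooth uniformly hyperbolic attractors both are differentiable \cite{C,R}. The differentiability of the measure, known as \emph{linear response}, extends to certain partially hyperbolic systems \cite{D,Z,AB}. Critical points are a well known obstruction to it. In the quadratic family the SRB measure is discontinuous, and even along good parameters it can be merely H\"older continuous \cite{BBS}; see \cite{Ba} for a survey.

The maps of the cylinder introduced by Viana \cite{V} are the basic example in which critical points coexist with positive Lyapunov exponents on a whole open set of systems. Their SRB measures were constructed by Alves \cite{Al}, and Alves and Viana \cite{AV} showed that they are unique and vary continuously. Alves, Oliveira and Tahzibi \cite{AOT} then proved the continuity of the entropy. Later work established continuity of the entropy for H\'enon maps at Benedicks-Carleson parameters \cite{ACF}, and continuity and H\"older continuity for families of piecewise expanding maps \cite{AP,AE}. For Viana maps we know of no earlier H\"older estimate for the measure or the entropy, nor of any result limiting their smoothness. The induced maps used in \cite{AOT} are not well suited to such questions, since the estimates they provide are only stretched exponential \cite{ALP,G}.

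We answer both regularity questions for Viana maps whose base has large degree, and the two answers are different. The SRB measure has linear response at every map and in every direction. The entropy is $1/2$-H\"older, and the exponent $1/2$ cannot be improved on any open subset.

The source of the exponent is easy to describe. The entropy is the integral of $\log|\det Df|$, which is singular on the critical curve, and the SRB measure is spread along nearly horizontal curves. A curve that is almost tangent to the critical one contributes a term like $\int\log|\theta^2-t|\,d\theta$, which has a square root singularity at $t=0$. Averaging over the curves might remove these singularities. We show that it does not for a dense set of maps: a periodic orbit through the critical set concentrates so much mass near its unstable curve that a single tangency is felt. For the upper bound the difficulty is the opposite one, since the displacement of the curves under a perturbation grows exponentially with time. We overcome it by estimating the recurrence to the critical set with the Jacobian as a weight (Lemma~\ref{l.weighted}).

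Several of our tools come from earlier work. Admissible curves and their non-flatness are due to Viana \cite{V}. Norms defined by integration along curves go back to Dolgopyat \cite{D} and Gou\"ezel and Liverani \cite{GL}, and norms defined by cones of frequencies to Baladi and Tsujii \cite{BT}. The idea that transversality of unstable directions produces almost orthogonality is Tsujii's \cite{T1,T2}. It has been turned into spectral gaps for maps without critical points in \cite{AGT,F,Z,CL}, and \cite{Z} is the closest predecessor of our result on linear response. We deal with the fold by working with observables instead of densities; the densities need not belong to any $L^p$ with $p>1$ (Remark~\ref{r.Lp}). Uniformity in the map is obtained in the spirit of \cite{KL}. The response of singular observables in uniformly hyperbolic systems is studied in \cite{BKL}.

\section{Statement of results}

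\subsection{Viana maps}

Fix $a_0\in(1,2)$ such that $0$ is strictly pre-periodic for $Q(x)=a_0-x^2$. We assume that $Q$ is topologically mixing on $[Q^2(0),Q(0)]$, as happens when $Q$ is not renormalizable; this assumption is implicit in property (v$_2$) below. Let $S^1=\RR/\ZZ$ and
\[
f_\alpha(\theta,x)=\big(d\theta,\ a(\theta)-x^2\big),\qquad a(\theta)=a_0+\alpha\sin 2\pi\theta,
\]
where $d\ge16$ is an integer. Choose a symmetric compact interval $I\subset(-2,2)$ that $Q$ maps into its interior, and put $M=S^1\times I$. Fix an integer $r\ge10$. The set $\cv$ of \emph{Viana maps} is an open ball around $f_\alpha$ in $C^r(M,M)$. It is always understood that $\alpha>0$ is small enough, depending on $a_0$ and $d$, and that the radius of $\cv$ is small enough, depending on all previous choices.

We use the following known properties of every $f\in\cv$.
\begin{enumerate}
\item[(v$_1$)] \emph{$f$ has a unique SRB measure $\mu_f$. It is ergodic and absolutely continuous, and its basin has full Lebesgue measure in $M$} \cite{Al,AV}.
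\item[(v$_2$)] \emph{Every non-empty open subset of $M$ has an iterate that contains the attractor $\Lambda_f=\bigcap_{n\ge0}f^n(M)$} \cite[Theorem C]{AV}.
\item[(v$_3$)] \emph{$f$ induces on some disk $\Delta$ a uniformly expanding map with full branches and bounded distortion, and $\mu_f|\Delta$ is equivalent to Lebesgue measure on $\Delta$} \cite{ALP}, \cite[Section 2.3 and Proposition 3.1]{AOT}.
\item[(v$_4$)] \emph{The SRB entropy $h(f):=h_{\mu_f}(f)$ equals $\int\log|\det Df|\,d\mu_f$} \cite[Proposition 4.2]{AOT}.
\end{enumerate}

\subsection{Regularity of entropy}

In all the statements below $d_0$ is an absolute constant. In particular, it does not depend on $a_0$, $\alpha$ or $r$.

\begin{maintheorem}\label{t.holder}
If $d\ge d_0$, there is $C>0$ such that
\[
|h(g)-h(f)|\le C\,\|g-f\|_{C^1}^{1/2}\quad\text{for all }f,g\in\cv.
\]
\end{maintheorem}

This is proved in Section~\ref{s.holder}. The exponent is optimal everywhere in $\cv$, even if perturbations are measured in the $C^r$ norm.

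\begin{maintheorem}\label{t.sharp}
If $d\ge d_0$, there is a residual set of maps $f\in\cv$ such that
\begin{equation}\label{e.sharp}
\limsup_{g\to f}\frac{|h(g)-h(f)|}{\|g-f\|_{C^r}^{\beta}}=\infty\quad\text{for every }\beta>\frac12 .
\end{equation}
In particular, the SRB entropy is not differentiable at a generic Viana map.
\end{maintheorem}

\begin{maincorollary}\label{c.curve}
Let $d\ge d_0$ and $f\in\cv$. There is a $C^\infty$ curve $t\mapsto f_t\in\cv$ with $f_0=f$ such that $t\mapsto h(f_t)$ is not $\beta$-H\"older on any neighborhood of $0$, for any $\beta>1/2$.
\end{maincorollary}

These two results are proved in Section~\ref{s.sharp}.

\subsection{Linear response}

Averages of smooth observables behave much better than the entropy.

\begin{maintheorem}\label{t.response}
If $d\ge d_0$ and $\varphi\in C^2(M)$, then $f\mapsto\int\varphi\,d\mu_f$ is continuously Fr\'echet differentiable on $\cv$. Its derivative at $f$ in the direction $X\in C^r(M,\RR^2)$ is
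\[
\sum_{n=0}^\infty\int D(\varphi\circ f^n)(f(z))\,X(z)\,d\mu_f(z),
\]
and the series converges exponentially fast, uniformly in $f$.
\end{maintheorem}

The proof is given in Section~\ref{s.response}, and its estimates are needed for the other results.

\begin{Remark}
The value of $d_0$ given by our proof is far larger than $16$, and we work in a $C^{10}$ neighborhood of $f_\alpha$, whereas \cite{V,AOT} use a $C^3$ neighborhood. We do not know whether the theorems hold for $16\le d<d_0$.
\end{Remark}

\section{Admissible curves}\label{s.curves}

This section fixes notation and collects the geometric estimates. We assume $d\ge100$. The letters $C,c$ denote positive constants which may depend on $a_0,d,\alpha,r$, but not on the maps in $\cv$, and which remain valid when $\cv$ is shrunk. We write $\mu(u)=\int u\,d\mu$, and $\pi_1,\pi_2$ for the coordinates $\theta,x$.

It is convenient to work on the torus $\TT=S^1\times(\RR/8\ZZ)\supset M$, with normalized Lebesgue measure $m$. Choose a smooth function $q\colon\RR/8\ZZ\to\RR$ such that $q(x)=-x^2$ near $I$, $|q'|\le4$, the values of $a_0+q$ lie in the interior of $I$, and $q$ has exactly two critical points, both non-degenerate. Put
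\[
F(\theta,x)=(d\theta,\ a(\theta)+q(x)).
\]
Extend $f\in\cv$ to $\TT$ as $F+E(f-f_\alpha)$, where $E$ is a linear extension operator bounded in each $C^j$ norm, $j\le r$. Then $\cv$ is a convex set of maps $C^r$-close to $F$ which send $\TT$ into the interior of $M$. Observables are also extended by $E$. We use the same symbol for $f$ and for its lift to $\RR\times(\RR/8\ZZ)$ close to $F$, so that
\begin{equation}\label{e.drift}
|\pi_1f^n(\theta,x)-d^n\theta|\le\ve_0d^n,
\end{equation}
where $\ve_0\le1$ tends to $0$ with the radius of $\cv$. Set
\[
J_f=\frac1d\det Df,\qquad J_f^{(n)}=\prod_{j=0}^{n-1}J_f\circ f^j .
\]
The function $J_f$ is $C^{r-1}$-close to $q'(x)$. Thus $|J_f|\le 9/2$ and $m\{|J_f|\le\delta\}\le C\delta$.

Every $f\in\cv$ factors as
\begin{equation}\label{e.factor}
f=T\circ\Phi\circ H,\qquad T(\theta,x)=(d\theta,\,x+a(\theta)),\quad H(\theta,x)=\big(\tfrac1d\pi_1f(\theta,x),\,x\big).
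\end{equation}
Here $H$ is a diffeomorphism close to the identity, and $\Phi(\theta,x)=(\theta,\phi(\theta,x))$, where $\phi=\pi_2f\circ H^{-1}-a$ is $C^r$-close to $q$. In particular $\Phi$ is at most $2$-to-$1$, and $f$ is at most $2d$-to-$1$.

\subsection{Iteration of curves}

A function $\gamma\colon\RR\to\RR$, identified with its graph, is an \emph{admissible curve} if it has a Lipschitz sixth derivative and
\[
|\gamma'|\le\frac{7\alpha}d,\qquad|\gamma''|\le\frac\alpha d,\qquad|\gamma^{(j)}|\le L_j\quad(3\le j\le7),
\]
for constants $L_j\ge1$ chosen in the next lemma. Its image $f_*\gamma$ is defined by
\[
f(\theta,\gamma(\theta))=\big(G(\theta),\,(f_*\gamma)(G(\theta))\big).
\]
This makes sense because $d-1\le G'\le d+1$.

\begin{Lemma}\label{l.adm}
For suitable $L_j$, if $\gamma$ is admissible and $f\in\cv$, then $f_*\gamma$ is admissible and
\begin{equation}\label{e.shape}
|d\,(f_*\gamma)'\circ G-a'|\le\frac\alpha2,\qquad|d^2(f_*\gamma)''\circ G-a''|\le\frac\alpha2 .
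\end{equation}
\end{Lemma}

\begin{proof}
For $f=F$ the two expressions are $|q'\gamma'|\le28\alpha/d$ and $|q''(\gamma')^2+q'\gamma''|$. Both are at most $\alpha/3$ when $\alpha$ is small. So \eqref{e.shape} holds on a small $\cv$, and it gives the required bounds on the first two derivatives. For $j\ge3$, the function $(f_*\gamma)^{(j)}\circ G$ is the sum of $\gamma^{(j)}$ times a factor of modulus at most $5(d-1)^{-j}<1/2$, and of a term bounded in terms of the lower derivatives of $\gamma$. Hence the $L_j$ can be chosen successively.
\end{proof}

Write $f^n(\theta,\gamma(\theta))=(G_n(\theta),\gamma_n(G_n(\theta)))$, where $\gamma_n=f^n_*\gamma$, and let $k_n=G_n^{-1}$. The map $k_n$ is a composition of $n$ contractions with derivative between $(d+1)^{-1}$ and $(d-1)^{-1}$ and with bounded higher derivatives. Differentiating the sum which expresses $\log k_n'$, we get by induction on $j$ the usual distortion bounds
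\begin{equation}\label{e.dist}
|k_n^{(j)}|\le Ck_n'\qquad(1\le j\le6).
\end{equation}

We call a curve \emph{bent} if it is the image of an admissible curve under some map in $\cv$. Bent curves take values in $I$.

\begin{Lemma}\label{l.bent}
Let $\gamma$ be bent, $g\in\cv$ and $y(\theta)=J_g(\theta,\gamma(\theta))$. On any interval $\omega$ of length one, either $|y'|\ge c$ everywhere or $|y''|\ge c$ everywhere. Consequently, for all $t\in\RR$ and $\delta>0$, the set $\{\theta\in\omega:|y(\theta)-t|\le\delta\}$ has measure at most $C\delta^{1/2}$.
\end{Lemma}

\begin{proof}
On an interval of length $1/(d-1)$, one of $|\cos2\pi\theta|$ and $|\sin2\pi\theta|$ stays above $1/2$. By \eqref{e.shape}, either $d|\gamma'|\ge2\alpha$ on $\omega$ or $d^2|\gamma''|\ge2\alpha$ on $\omega$. The $C^2$ norm of $y+2\gamma$ tends to zero with the radius of $\cv$, and the lemma follows.
\end{proof}

\subsection{Integration along curves}

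For a continuous function $u$ on $\TT$ and $j\in\{1,5\}$, define
\[
|u|_j=\sup_{\gamma,\varphi}\Big|\int\varphi(\theta)\,u(\theta,\gamma(\theta))\,d\theta\Big|,
\]
where $\gamma$ is admissible, $\varphi$ is supported in an interval of length $2$, and $\|\varphi\|_{C^j}\le1$. Clearly $|u|_5\le|u|_1\le2\|u\|_\infty$ and $|wu|_5\le C\|w\|_{C^5}|u|_5$.

\begin{Lemma}\label{l.weak}
For $f,g\in\cv$, $n\ge0$, $t\in\RR$ and $\delta>0$ we have
\begin{gather}
|u\circ f^n|_5\le C|u|_5,\qquad|u\circ f^n|_1\le C2^{-n}|u|_1+C|u|_5,\label{e.weak}\\
|\mu_f(u)|\le C|u|_5,\label{e.mu}\\
\mu_f\{|J_g-t|\le\delta\}\le C\delta^{1/2}.\label{e.strip}
\end{gather}
\end{Lemma}

\begin{proof}
Take a smooth partition of unity $\chi_i=\chi(\cdot-i)$, $i\in\ZZ$, with $\supp\chi\subset[-1,1]$. Then
\[
\int\varphi(\theta)\,u(f^n(\theta,\gamma(\theta)))\,d\theta=\sum_i\int\chi_i(s)\,\varphi(k_n(s))\,k_n'(s)\,u(s,\gamma_n(s))\,ds .
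\]
By \eqref{e.dist}, the numbers $k_n'(i)$ corresponding to the non-zero terms have bounded sum, and the $i$-th test function has $C^5$ norm at most $Ck_n'(i)\|\varphi\|_{C^5}$. This gives the first inequality. If we only know $\|\varphi\|_{C^1}\le1$, we replace $\varphi\circ k_n$ by the constant $\varphi(k_n(i))$. The new test function has $C^5$ norm at most $Ck_n'(i)$, and the error has $C^1$ norm at most $C2^{-n}k_n'(i)$. This gives the second inequality.

Horizontal lines are admissible, so $|m(u\circ f^n)|\le C|u|_5$. Averaging in $n$ and using (v$_1$), we get \eqref{e.mu}. Finally, take a continuous $u$ between the indicators of $\{|J_g-t|\le\delta\}$ and $\{|J_g-t|\le2\delta\}$. By Lemma~\ref{l.bent}, $\mu_f(u)=\mu_f(u\circ f)\le C|u\circ f|_5\le C\delta^{1/2}$.
\end{proof}

\section{Linear response}\label{s.response}

Here we prove Theorem~\ref{t.response}. The main step is to show that composition with $f$ strongly contracts the high frequencies which admissible curves can detect.

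\subsection{A Lasota-Yorke inequality}

Write $u=\sum_\xi\hat u(\xi)e_\xi$, where $e_\xi(z)=e^{i\xi\cdot z}$ and $\xi=(\xi_1,\xi_2)\in2\pi\ZZ\times\frac\pi4\ZZ$. For $0<\lambda\le1$, let $P_\lambda$ be the projection onto the frequencies in the cone $\Gamma_\lambda=\{|\xi_1|\le\lambda|\xi_2|\}$. Put $\kappa=8\alpha/d$ and, for $u\in C^2(\TT)$,
\[
[u]_\lambda=\|\partial_x^2P_\lambda u\|_{L^2},\qquad[u]=[u]_\kappa,\qquad|u|_*=\sup_\xi\frac{|\hat u(\xi)|}{1+|\xi|},\qquad\|u\|=[u]+|u|_1 .
\]
All these are bounded by $C\|u\|_{C^2}$, so it suffices to prove the inequalities of this subsection for trigonometric polynomials. Since horizontal lines are admissible,
\begin{equation}\label{e.star}
|u|_*\le C\min\{|u|_1,\|u\|_{L^1}\}.
\end{equation}
Every second derivative of $P_\lambda u$ has $L^2$ norm at most $[u]_\lambda$. Separating high and low frequencies, we get for every $\ve>0$
\begin{equation}\label{e.interp}
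\|P_\lambda u\|_{H^{7/4}}\le\ve[u]_\lambda+C_\ve|u|_* .
\end{equation}
We also use the Sobolev inequalities in two variables and in one variable:
\begin{equation}\label{e.sob}
\|v\|_\infty+\Big(\int_{S^1}\sup_x|\nabla v(\theta,x)|^2\,d\theta\Big)^{1/2}\le C\|v\|_{H^{7/4}} .
\end{equation}
Let $S_N$ be the projection onto the frequencies $|\xi|\le N$.

\begin{Lemma}\label{l.trace}
For $N\ge1$ we have $|u|_5+|\nabla u|_5+N|u-S_Nu|_5\le C([u]+|u|_*)$.
\end{Lemma}

\begin{proof}
If $\xi\notin\Gamma_\kappa$ and $\gamma$ is admissible, then $|\xi_1+\xi_2\gamma'|\ge|\xi_1|/8\ge c|\xi|$. Five integrations by parts give $|e_\xi|_5\le C|\xi|^{-5}$. So these frequencies contribute at most $C|u|_*\sum_{\xi\ne0}|\xi|^{-3}$ to each of the three terms. For $P_\kappa u$, the first two terms are bounded by means of \eqref{e.sob} and \eqref{e.interp}. For the third, the Cauchy-Schwarz inequality gives $\sum_{\xi\in\Gamma_\kappa,|\xi|>N}|\hat u(\xi)|\le C[u]/N$.
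\end{proof}

\begin{Lemma}\label{l.outside}
Let $f\in\cv$ be factored as in \eqref{e.factor}, let $w\in\{1,J_f^2\}$, and let $(\Psi,\lambda,\lambda')$ be one of the triples $(f,\kappa,\kappa)$, $(H,\kappa,2\kappa)$, $(\Phi,2\kappa,10\kappa)$. Then
\[
[\,w\cdot(u-P_{\lambda'}u)\circ\Psi\,]_\lambda\le C|u|_* .
\]
\end{Lemma}

\begin{proof}
Let $\eta\notin\Gamma_{\lambda'}$ and $\zeta=D\Psi(z)^{T}\eta$. When $f=F$, the vector $\zeta$ is respectively
\[
(d\eta_1+a'\eta_2,\ q'\eta_2),\qquad(\eta_1,\eta_2),\qquad(\eta_1,\ q'\eta_2).
\]
In the first case $|\zeta_1|\ge(1-2\pi/8)d|\eta_1|\ge20|\eta_1|$. Thus $|\zeta_1|\ge c|\eta|$ and $|\zeta_1|\ge\frac54\lambda|\zeta_2|$ in all three cases. For $f\in\cv$ the same holds with a smaller $c$ and with $\frac65$ in place of $\frac54$. Hence $|\zeta-\xi|\ge c(|\xi|+|\eta|)$ for all $\xi\in\Gamma_\lambda$ and all $z$.

Seven integrations by parts now show that the $\xi$-th Fourier coefficient of $w\cdot e_\eta\circ\Psi$ is $O((|\xi|+|\eta|)^{-7})$. Summing over $\eta$, the $\xi$-th coefficient of $w\cdot(u-P_{\lambda'}u)\circ\Psi$ is at most $C|u|_*(1+|\xi|)^{-4}$. This is still square summable after multiplication by $|\xi|^2$.
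\end{proof}

The gain comes from the factor $T$.

\begin{Lemma}\label{l.T}
There is an absolute constant $C_0$ such that, if $v=P_\kappa v$, then
\[
[v\circ T]_{10\kappa}\le C_0d^{-1/4}[v]+C\|v\|_\infty .
\]
\end{Lemma}

\begin{proof}
If $v=\sum_\zeta v_\zeta(\theta)e^{i\zeta x}$, then $v\circ T=\sum_\zeta v_\zeta(d\theta)e^{i\zeta a(\theta)}e^{i\zeta x}$. The terms with bounded $\zeta$ contribute at most $C\|v\|_\infty$. By Parseval's identity, it is enough to prove for large $|\zeta|$ that
\begin{equation}\label{e.bilinear}
\Big|\int_{S^1}\varphi(d\theta)\,e^{i\zeta a(\theta)}\,\overline{\psi(\theta)}\,d\theta\Big|\le C_0d^{-1/4}\|\varphi\|_{L^2}\|\psi\|_{L^2}
\end{equation}
whenever $\varphi$ has frequencies $|k|\le\kappa|\zeta|$ and $\psi$ has frequencies $|l|\le10\kappa|\zeta|=80\alpha|\zeta|/d$.

Let $\chi_j$, $0\le j<d$, be a smooth partition of unity on $S^1$, with $\chi_j$ supported in $I_j=[\frac{j-1}d,\frac{j+1}d]$. Let $\varphi_j$ be the part of $\varphi$ formed by the frequencies $k$ with
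\begin{equation}\label{e.resonant}
|dk+\zeta a'(j/d)|\le200\,\alpha|\zeta|/d .
\end{equation}
As $|a''|\le40\alpha$, any other $k$ satisfies $|dk-l+\zeta a'(\theta)|\ge80\alpha|\zeta|/d$ on $I_j$. For such $k$, two integrations by parts give $\int\chi_je^{i((dk-l)\theta+\zeta a(\theta))}d\theta=O(\zeta^{-2})$. There are $O(\zeta^2)$ pairs $(k,l)$. So, up to an error $C|\zeta|^{-1}\|\varphi\|_{L^2}\|\psi\|_{L^2}$, the left side of \eqref{e.bilinear} is at most
\[
\sum_j\int_{I_j}|\varphi_j(d\theta)\psi(\theta)|\,d\theta\le\sum_j\Big(\frac2d\Big)^{1/2}\|\varphi_j\|_{L^2}\|\psi\|_{L^2(I_j)}\le\frac2{\sqrt d}\Big(\sum_j\|\varphi_j\|_{L^2}^2\Big)^{1/2}\|\psi\|_{L^2}.
\]
For fixed $k$, condition \eqref{e.resonant} confines $\cos(2\pi j/d)$ to an interval of length $64/d$. This allows at most $C_1\sqrt d$ values of $j$, with $C_1$ absolute. Hence $\sum_j\|\varphi_j\|_{L^2}^2\le C_1\sqrt d\,\|\varphi\|_{L^2}^2$, and \eqref{e.bilinear} follows.
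\end{proof}

We put $\rho=10^{-16}$ and choose $d_0\ge100$ so that $31\cdot17\,C_0d_0^{-1/4}\le\rho/2$. From now on $d\ge d_0$.

\begin{Proposition}\label{p.LY}
For $f\in\cv$ and $w\in\{1,J_f^2\}$ we have $[\,w\cdot u\circ f\,]\le\rho[u]+C|u|_*$.
\end{Proposition}

\begin{proof}
We first claim that every $\varphi\in C^2(\TT)$ satisfies
\begin{equation}\label{e.two}
[\,w\cdot\varphi\circ H\,]_\kappa\le31[\varphi]_{2\kappa}+C\|\varphi\|_\infty,\qquad[\varphi\circ\Phi]_{2\kappa}\le17[\varphi]_{10\kappa}+C\|\varphi\|_\infty .
\end{equation}
For the first inequality, Lemma~\ref{l.outside} allows us to replace $\varphi$ by $\psi=P_{2\kappa}\varphi$ on the left. Since $|w|\le25$ and $H$ is close to the identity,
\[
\|\partial_x^2(w\cdot\psi\circ H)\|_{L^2}\le30[\varphi]_{2\kappa}+C\|\psi\|_{H^1},
\]
and \eqref{e.interp} takes care of the last term. For the second inequality we replace $\varphi$ by $\psi=P_{10\kappa}\varphi$ in the same way, and compute
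\[
\partial_x^2(\psi\circ\Phi)=(\partial_x\phi)^2\,(\partial_x^2\psi)\circ\Phi+\partial_x^2\phi\,(\partial_x\psi)\circ\Phi .
\]
We have $(\partial_x\phi)^4\le125|\det D\Phi|$, and $\Phi$ is at most $2$-to-$1$. By change of variables, the first summand has $L^2$ norm at most $\sqrt{250}\,[\varphi]_{10\kappa}\le16[\varphi]_{10\kappa}$. As $\Phi$ preserves $\theta$, the second has $L^2$ norm at most $C\|\psi\|_{H^{7/4}}$, by \eqref{e.sob}. Using \eqref{e.interp} again, we get \eqref{e.two}.

Now let $v=P_\kappa u$. Lemma~\ref{l.outside}, \eqref{e.two} and Lemma~\ref{l.T} give
\[
[\,w\cdot u\circ f\,]\le[\,w\cdot v\circ T\circ\Phi\circ H\,]+C|u|_*\le\frac\rho2[u]+C\|v\|_\infty+C|u|_* .
\]
To finish, bound $\|v\|_\infty$ by \eqref{e.sob} and \eqref{e.interp}, with $\ve$ small.
\end{proof}

Iterating the case $w=1$, and using \eqref{e.star} and \eqref{e.weak}, we obtain
\begin{equation}\label{e.LY1}
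\|u\circ f^n\|\le\rho^n[u]+C|u|_1 .
\end{equation}
Applying this to $u\circ f^{\lfloor n/2\rfloor}$ and using \eqref{e.weak} once more, we obtain
\begin{equation}\label{e.LY2}
\|u\circ f^n\|\le C2^{-n/2}\|u\|+C|u|_5 .
\end{equation}

\subsection{Uniform convergence to equilibrium}

We need a qualitative mixing property of the single map $F$.

\begin{Lemma}\label{l.mix}
If $u$ is continuous and $v\in L^1(m)$, then $m(v\cdot u\circ F^n)\to m(v)\mu_F(u)$.
\end{Lemma}

\begin{proof}
Let $\mu_F(A)>0$. By ergodicity, some iterate of $A$ meets the disk $\Delta$ of (v$_3$) in positive measure. It therefore fills all but an arbitrarily small proportion of some cylinder of the induced map. By bounded distortion, suitable iterates of $A$ cover $\Delta$ up to sets of arbitrarily small Lebesgue measure. By (v$_2$), the same is true with $\Lambda_F$ in place of $\Delta$. Hence the non-decreasing sequence $\mu_F(F^n(A))$ tends to $1$. This is Rokhlin's criterion for exactness \cite{Ro}, so $\mu_F$ is mixing.

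Lebesgue almost every orbit enters $\Delta$, and preimages of Lebesgue null sets are null. Thus $vm$ is a countable sum of measures, each of which has an iterate absolutely continuous with respect to $\mu_F$. The lemma follows from mixing.
\end{proof}

Given $f,g\in\cv$, write $X=g-f$ and $f_s=f+sX$. Then
\begin{equation}\label{e.segment}
u\circ g-u\circ f=\int_0^1X\cdot(\nabla u)\circ f_s\,ds .
\end{equation}
By \eqref{e.weak} and Lemma~\ref{l.trace}, for any $X\in C^5(\TT,\RR^2)$ and any $\tilde f\in\cv$,
\begin{equation}\label{e.pert}
|X\cdot(\nabla u)\circ\tilde f|_5\le C\|X\|_{C^5}\|u\| .
\end{equation}

\begin{Proposition}\label{p.gap}
There is $\tau<1$ such that $\|u\circ f^n-\mu_f(u)\|\le C\tau^n\|u\|$ for all $f\in\cv$, $u\in C^2(\TT)$ and $n\ge0$.
\end{Proposition}

\begin{proof}
For fixed $\xi$, the functions $e_\xi\circ F^n-\mu_F(e_\xi)$ are bounded in $\|\cdot\|$ by \eqref{e.LY1}, and each of their Fourier coefficients tends to zero by Lemma~\ref{l.mix}. By Lemma~\ref{l.trace} they tend to zero in $|\cdot|_5$. Split a general $u$ as $S_Nu+(u-S_Nu)$. Lemmas~\ref{l.weak} and~\ref{l.trace} give
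\[
|u\circ F^n-\mu_F(u)|_5\le C\|u\|\Big(\frac1N+\sum_{|\xi|\le N}(1+|\xi|)\,|e_\xi\circ F^n-\mu_F(e_\xi)|_5\Big).
\]
Therefore $|u\circ F^n-\mu_F(u)|_5\le\ve_n\|u\|$, where $\ve_n\to0$ does not depend on $u$.

Next, the difference $u\circ f^n-u\circ F^n$ is the sum over $0\le j<n$ of the functions $(u\circ F^j\circ f-u\circ F^j\circ F)\circ f^{n-1-j}$. By \eqref{e.weak}, \eqref{e.segment}, \eqref{e.pert} and \eqref{e.LY1}, its norm $|\cdot|_5$ is at most $Cn\|f-F\|_{C^5}\|u\|$. Applying \eqref{e.LY2} to $u\circ f^n-\mu_F(u)$, we find
\[
\|u\circ f^{2n}-\mu_F(u)\|\le C\big(2^{-n/2}+\ve_n+n\|f-F\|_{C^5}\big)\|u\| .
\]
Since $\mu_f(u)-\mu_F(u)=\mu_f(u\circ f^{2n}-\mu_F(u))$, inequality \eqref{e.mu} lets us replace $\mu_F(u)$ by $\mu_f(u)$ at the cost of increasing $C$. Fix $n$ large and then shrink $\cv$, so that $\|u\circ f^{2n}-\mu_f(u)\|\le\frac12\|u\|$. Iterating this on functions with $\mu_f(u)=0$, and using \eqref{e.LY1} for the intermediate times, we get the result.
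\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.response}]
Let $u\in C^2(\TT)$. By Proposition~\ref{p.gap} and \eqref{e.mu}, $\mu_g(u\circ f^n)\to\mu_f(u)$. Using the $g$-invariance of $\mu_g$ and \eqref{e.segment}, we get
\begin{equation}\label{e.response}
\begin{split}
\mu_g(u)-\mu_f(u)&=\sum_{n\ge0}\mu_g(u\circ f^n\circ g-u\circ f^n\circ f)\\
&=\sum_{n\ge0}\int_0^1\mu_g\big(X\cdot\nabla(u\circ f^n)\circ f_s\big)\,ds .
\end{split}
\end{equation}
For $f,g,\tilde f\in\cv$, consider the linear functional $R_n(f,g,\tilde f)\colon X\mapsto\mu_g(X\cdot\nabla(u\circ f^n)\circ\tilde f)$ on $C^r$. The gradient ignores constants, so \eqref{e.mu}, \eqref{e.pert} and Proposition~\ref{p.gap} give
\begin{equation}\label{e.term}
|R_n(f,g,\tilde f)X|\le C\tau^n\|X\|_{C^5}\|u\| .
\end{equation}
In particular
\begin{equation}\label{e.lip}
|\mu_g(u)-\mu_f(u)|\le C\|g-f\|_{C^5}\|u\|,
\end{equation}
and $g\mapsto\mu_g$ is weakly continuous. The unit ball of $C^r$ is precompact in $C^0$, so each $R_n$ depends continuously on $(f,g,\tilde f)$ in operator norm. By \eqref{e.term}, so does $R=\sum_nR_n$. Now \eqref{e.response} reads $\mu_g(u)-\mu_f(u)=\int_0^1R(f,g,f_s)(g-f)\,ds$. Thus $f\mapsto\mu_f(u)$ is $C^1$, with derivative $R(f,f,f)$.
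\end{proof}

\section{H\"older continuity of entropy}\label{s.holder}

To prove Theorem~\ref{t.holder} we cut $\log|J_g|$ into pieces supported in thinner and thinner strips around the critical set, and estimate the response of each piece. The late terms of \eqref{e.response} are controlled by the previous section. For the early terms we need the following lemma. It improves the bound $\delta^{1/2}$ of Lemma~\ref{l.bent} by an exponential factor, even though orbits are weighted by their Jacobian.

\begin{Lemma}\label{l.weighted}
Let $f,g\in\cv$, let $\gamma$ be bent, and let $\omega$ be an interval of length one. If $n\ge0$ and $0<\delta\le10^{-8n}$, then
\[
\int_\omega\Big(|J_f^{(n)}|\,\one_{\{|J_g\circ f^n|\le\delta\}}\Big)(\theta,\gamma(\theta))\,d\theta\le C\,4^{-n}\delta^{1/2}.
\]
\end{Lemma}

\begin{proof}
Let $Lu=J_f^2\cdot u\circ f$. Since $J_f^2\le5|\det Df|/d$ and $f$ is at most $2d$-to-$1$, we have $\|Lu\|_{L^1}\le10\|u\|_{L^1}$. Proposition~\ref{p.LY}, \eqref{e.star} and Lemma~\ref{l.trace} then yield
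\[
|L^nu|_5\le C\big(\rho^n[u]+10^n\|u\|_{L^1}\big).
\]
Take $u=\chi(J_g/\ve)$, where $\chi\ge0$ is a bump function equal to $1$ on $[-1,1]$. Let $\omega'$ be the interval of length $3$ concentric with $\omega$. We obtain, for every $\ve>0$,
\begin{equation}\label{e.coarse}
\int_{\omega'}\Big(\big(J_f^{(n)}\big)^2\,\one_{\{|J_g\circ f^n|\le\ve\}}\Big)(\theta,\gamma(\theta))\,d\theta\le C\big(\rho^n\ve^{-2}+10^n\ve\big).
\end{equation}
We use this estimate at a scale coarser than $\delta$ to count the near tangencies with the critical set.

Consider the intervals $I_i=[i,i+1]$ that meet $G_n(\omega)$, and let $\omega_i=k_n(I_i)\subset\omega'$. By \eqref{e.dist}, $k_n'$ is comparable to $|\omega_i|$ on $I_i$. Put
\[
y(s)=J_g(s,\gamma_n(s)),\qquad W(s)=J_f^{(n)}\big(k_n(s),\gamma(k_n(s))\big),\qquad\eta=\tfrac12\,400^{-n}.
\]
Then $|W|\le5^n$. The $j$-th factor of $W$ has derivative $O((d-1)^{j-n})$, so $|W'|\le C5^n$. We have to bound $\sum_i|\omega_i|\int_{I_i}|W|\one_{\{|y|\le\delta\}}\,ds$.

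By Lemma~\ref{l.bent}, $y$ has at most two intervals of monotonicity in $I_i$. So the part of $I_i$ where $|y|\le\delta$ and $|y'|\ge\eta$ has measure at most $4\delta/\eta$. These parts contribute at most $C2000^n\delta\le C5^{-n}\delta^{1/2}$ in total.

There remain the sets $E_i=\{s\in I_i:|y(s)|\le\delta,\ |y'(s)|\le\eta\}$, each of measure at most $C\delta^{1/2}$. Let $w_i$ be the maximum of $|W|$ on $E_i$, with $w_i=0$ if $E_i$ is empty. Take a subinterval of $I_i$ of length $\eta$ containing a point where the maximum is attained. On it we have $W^2\ge w_i^2-C25^n\eta$. We also have $|y|\le C'\eta^2$ there, for a constant $C'$, because $\delta\le4\eta^2$ and $y''$ is bounded. Hence
\[
w_i^2\le\frac1\eta\int_{I_i}W^2\,\one_{\{|y|\le C'\eta^2\}}\,ds+C25^n\eta .
\]
Multiply by $|\omega_i|$, sum over $i$, and use \eqref{e.coarse} with $\ve=C'\eta^2$. As $400^5\rho<1/16$,
\[
\sum_i|\omega_i|w_i^2\le C\big(\rho^n\eta^{-5}+25^n\eta\big)\le C16^{-n}.
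\]
By the Cauchy-Schwarz inequality, $\sum_i|\omega_i|w_i\le C4^{-n}$. So the sets $E_i$ contribute at most $C4^{-n}\delta^{1/2}$.
\end{proof}

Fix a smooth function $\psi_0$ on $\RR$ with $\psi_0(y)=\log|y|$ for $|y|\ge1$. Then the function $\psi(y)=\psi_0(2y)-\psi_0(y)-\log2$ is supported in $[-1,1]$, and
\begin{equation}\label{e.dyadic}
\log|y|=\psi_0(y)+\sum_{k\ge0}\psi(2^ky)\qquad(y\ne0).
\end{equation}

\begin{Proposition}\label{p.thin}
Let $f,g\in\cv$, $0<\delta\le1$ and $u=\psi(J_g/\delta)$. Then
\[
|\mu_g(u)-\mu_f(u)|\le C\big(\delta^{-1/2}\|g-f\|_{C^0}+\|g-f\|_{C^5}\big).
\]
\end{Proposition}

\begin{proof}
Let $X=g-f$, and let $N$ be the largest integer with $\delta\le10^{-8N}$. Then $\rho^N\le C\delta^2$ and $[u]\le C\delta^{-2}$, so $\|u\circ f^N\|\le C$ by \eqref{e.LY1}. By \eqref{e.term}, applied to $u\circ f^N$, the terms of \eqref{e.response} with $n\ge N$ add up to at most $C\|X\|_{C^5}$. In view of \eqref{e.mu}, and since $5^N\delta^{1/2}\le1$, it suffices to prove that
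\begin{equation}\label{e.early}
|X\cdot\nabla(u\circ f^n)\circ f_s|_5\le C\big(2^{-n}\delta^{-1/2}\|X\|_{C^0}+5^n\delta^{1/2}\|X\|_{C^1}\big)\quad\text{for }n<N .
\end{equation}

After pushing the curve forward by $f_s$, each integral in the definition of the left side takes the form
\[
\mathcal I=\int D(u\circ f^n)(z_0(\theta))\,Z(\theta)\,d\theta,\qquad z_0(\theta)=(\theta,\gamma(\theta)).
\]
Here $\gamma$ is bent, and $Z$ is a vector valued function, supported in an interval of length $2(d+1)$, with $\|Z\|_{C^j}\le C\|X\|_{C^j}$ for $j=0,1$. Let $z_j=f^j\circ z_0$ and $e=(0,1)$, and decompose
\[
Df^j(z_0)Z=A_jz_j'+B_je .
\]
Comparing first coordinates and determinants, we find $Df(z_j)e=c_jz_{j+1}'+b_je$, with
\[
c_j=\frac{\partial_x(\pi_1f)(z_j)}{G_{j+1}'},\qquad b_j=\frac{d\cdot G_j'}{G_{j+1}'}\,J_f(z_j).
\]
Thus $A_{j+1}=A_j+c_jB_j$ and $B_{j+1}=b_jB_j$. Using \eqref{e.dist}, we have
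\[
|b_j|\le\min\{5,\,2|J_f(z_j)|\},\qquad|b_j'|\le CG_j',\qquad|c_j|\le1/G_{j+1}',\qquad|c_j'|\le C .
\]
It follows that $|B_j|\le C5^j\|Z\|_{C^0}$ and $|B_j'|\le C5^jG_j'\|Z\|_{C^1}$, and then that
\[
|A_n'|\le C5^n\|X\|_{C^1},\qquad|B_n|\le C2^n|J_f^{(n)}(z_0)|\,\|X\|_{C^0}.
\]
Integrating by parts the component along the curve, we get
\[
\mathcal I=-\int A_n'\,u(z_n)\,d\theta+\int B_n\,\partial_xu(z_n)\,d\theta .
\]
Both integrands vanish unless $|J_g(z_n)|\le\delta$. By Lemma~\ref{l.bent} and \eqref{e.dist}, the first integral is at most $C5^n\delta^{1/2}\|X\|_{C^1}$ in modulus. Since $|\partial_xu|\le C/\delta$, Lemma~\ref{l.weighted} bounds the second by $C2^{-n}\delta^{-1/2}\|X\|_{C^0}$. This proves \eqref{e.early}.
\end{proof}

The next estimate is used for both Theorem~\ref{t.holder} and Theorem~\ref{t.sharp}. For the latter it is essential that the square root falls only on the $C^0$ norm.

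\begin{Proposition}\label{p.entropy}
For all $f,g\in\cv$,
\[
\Big|h(g)-h(f)-\int\log\Big|\frac{J_g}{J_f}\Big|\,d\mu_f\Big|\le C\big(\|g-f\|_{C^0}^{1/2}+\|g-f\|_{C^5}^{9/10}\big).
\]
\end{Proposition}

\begin{proof}
Write $t_j=\|g-f\|_{C^j}$. By (v$_4$), the left side equals $|(\mu_g-\mu_f)(\log|J_g|)|$. Expand the logarithm by \eqref{e.dyadic}; the series converges in $L^1$ for both measures, by \eqref{e.strip}. The term $\psi_0(J_g)$ contributes at most $Ct_5$, by \eqref{e.lip}. By \eqref{e.strip} and Proposition~\ref{p.thin}, the other terms contribute at most
\[
C\sum_{k\ge0}\min\{2^{-k/2},2^{k/2}t_0\}+C\sum_{k\ge0}\min\{2^{-k/2},t_5\}\le C\big(t_0^{1/2}+t_5^{9/10}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.holder}]
We keep the notation $t_j$. As $|J_g-J_f|\le Ct_1$, we get from \eqref{e.dyadic} and \eqref{e.strip}
\[
\int\big|\log|J_g|-\log|J_f|\big|\,d\mu_f\le Ct_1+C\sum_{k\ge0}2^{-k/2}\min\{1,2^kt_1\}\le Ct_1^{1/2}.
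\]
Moreover $t_{10}$ is bounded, so the interpolation inequality $t_5\le Ct_1^{5/9}t_{10}^{4/9}$ gives $t_5^{9/10}\le Ct_1^{1/2}$. Now apply Proposition~\ref{p.entropy}.
\end{proof}

\section{Optimality of the exponent}\label{s.sharp}

We now prove Theorem~\ref{t.sharp} and Corollary~\ref{c.curve}. Everything in this section takes place in $M$ or in its lift $\RR\times I$. There the critical set $\cc_f=\{J_f=0\}$ is the graph of a $1$-periodic function $\gamma_c$ which is $C^7$-small, hence admissible.

Let $p=(\theta_p,x_p)$ be a lift of a point fixed by $f^\ell$. Then $f^\ell(p)=p+(i,0)$ for some integer $i$, and $\Psi=f^\ell-(i,0)$ fixes $p$. An \emph{unstable curve} of $p$ is an admissible curve $\gamma_p$ through $p$ with $\Psi_*\gamma_p=\gamma_p$. Such a curve exists by the Schauder-Tychonoff theorem, since the admissible curves through $p$ form a convex set which is compact for locally uniform convergence. Note that $f^n_*\gamma_p$ is an unstable curve of $f^n(p)$.

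We say that $f$ has a \emph{critical tangency} if there is a periodic point $p$ whose orbit meets $\cc_f$, with an unstable curve $\gamma_p$ such that $\theta\mapsto J_f(\theta,\gamma_p(\theta))$ has a multiple zero. We show that such maps are dense, and then that they satisfy \eqref{e.sharp}.

\subsection{Density of critical tangencies}

Let $x_*>0.6$ be the positive fixed point of $Q$. Fix $b>0$ so small that $x_*-b>0.6$ and that $K=[Q^2(0)+5b,\,a_0-b]$ contains $[-3b,\,x_*+2b]$. Since $Q$ is mixing, there are $n_0\ge1$ and $x_\pm\in[x_*-b,x_*+b]$ with $\pm Q^{n_0}(x_\pm)>2b$. These choices depend only on $a_0$. So, for small $\alpha$ and $\cv$, all $g\in\cv$ and $\theta\in\RR$ satisfy
\begin{equation}\label{e.exit}
\pm\pi_2g^{n_0}(\theta,x_\pm)>b,\qquad|\pi_1g^{n_0}(\theta,x_\pm)-d^{n_0}\theta|\le1 .
\end{equation}
Let $\Sigma=S^1\times[x_*-b,x_*+b]$. As $|Q'|>1.2$ on this interval, each $f\in\cv$ sends the two boundary circles of $\Sigma$ to opposite sides of $\Sigma$. It also has an inverse branch which maps the lifted strip into itself and contracts distances by a factor $0.9$. Both $\cc_f$ and $f(\cc_f)$ are disjoint from $\Sigma$. Let $\Omega_f$ be the set of points whose forward orbit stays in $\Sigma$.

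\begin{Lemma}\label{l.hit}
The support of $\mu_f$ contains $S^1\times K$, and hence $\cc_f$. Every arc of an admissible curve contains a point with an iterate in $\Omega_f$.
\end{Lemma}

\begin{proof}
The interval $Q([0,a_0-b])$ contains $K$ in its interior. By \eqref{e.factor}, $f$ maps the arc $H^{-1}(\{\theta\}\times[0,a_0-b])\subset S^1\times K$ onto a vertical segment containing $\{d\theta\}\times K$. So $S^1\times K$ is contained in its own image, and therefore in $\Lambda_f$. The support of $\mu_f$ is forward invariant and contains $\Delta$, so it contains $\Lambda_f$ by (v$_2$).

By Proposition~\ref{p.gap}, the iterates of a smooth probability measure on the given arc converge weakly to $\mu_f$. Hence some iterate of the arc has points on both sides of $\Sigma$, and contains a subarc in $\Sigma$ joining the two boundary circles. The image of such a subarc contains another one. A nested intersection gives the required point.
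\end{proof}

\begin{Lemma}\label{l.sweep}
Suppose that the $f$-orbit of $z\in M\setminus\Sigma$ first meets $\Omega_f$ at time $N$, and let $U$ be a neighborhood of $w=f^{N-1}(z)$. There are $n\ge1$, $\Theta\in\RR$ and a segment $(g_t)_{t\in[-1,1]}$ in $\cv$, with $g_t-f$ of class $C^\infty$, supported in $U$ and arbitrarily $C^r$-small, such that the following holds for a given lift of $z$. If $\gamma_t$ are admissible curves through $z$, and
\[
\bar\gamma_t=(g_t^n)_*\gamma_t,\qquad y_t(s)=J_{g_t}(s,\bar\gamma_t(s)),
\]
then $y_{-1}>0$ and $y_1<0$ on $[\Theta-2d,\Theta+2d]$.
\end{Lemma}

\begin{proof}
By the minimality of $N$, the point $w$ lies outside $\Sigma$ and differs from $f^j(z)$ for $j<N-1$. Take a smooth $\chi$ supported in $U$, with $\chi(w)=1$, which vanishes on $\Sigma$ and at those points. For large $k$ put
\[
\theta_k=\pi_1f^{N+k}(z),\qquad v_\pm=f^{-k}(\theta_k,x_\pm)-f^N(z),
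\]
where $f^{-1}$ is the inverse branch on the lifted strip. Then $|v_\pm|\le2b(0.9)^k$. Let $(g_t)$ be the segment with endpoints $g_{\pm1}=f+\chi v_\pm$. By construction, $g_{\pm1}^{N+k}(z)=(\theta_k,x_\pm)$.

Set $n=N+k+n_0$ and $\Theta=d^{n_0}\theta_k$. By \eqref{e.exit}, $\pm\bar\gamma_{\pm1}>b$ at some point within distance $1$ of $\Theta$. Slopes are at most $7\alpha/d$, so $\pm\bar\gamma_{\pm1}>b-15\alpha>b/2$ on $[\Theta-2d,\Theta+2d]$. Since $J_{g_t}$ is close to $-2x$, the lemma follows.
\end{proof}

\begin{Proposition}\label{p.dense}
The $C^\infty$ maps with a critical tangency are dense in $\cv$.
\end{Proposition}

\begin{proof}
We start from a $C^\infty$ map $f\in\cv$ and perturb it twice.

\emph{First perturbation: a periodic critical point.} By Lemma~\ref{l.hit}, some $z\in\cc_f$ has an iterate in $\Omega_f$. The corresponding point $w$ is not critical, because $f(w)\in\Sigma$. Apply Lemma~\ref{l.sweep} with the closure of $U$ disjoint from $\cc_f$. Then $\cc_{g_t}=\cc_f$, and we take $\gamma_t=\gamma_c$.

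Let $\vartheta_t$ be the inverse of $\theta\mapsto\pi_1g_t^n(\theta,\gamma_c(\theta))$. We have $0<\vartheta_t'\le1/2$ and, by \eqref{e.drift}, $|\vartheta_t(s)-d^{-n}s|\le1$. So, with $i=\lfloor(1-d^{-n})\Theta\rfloor$, the equation $s-\vartheta_t(s)=i$ has a unique solution $s_t$. It is continuous in $t$, and $|s_t-\Theta|\le4$. By Lemma~\ref{l.sweep} and the intermediate value theorem, $y_t(s_t)=0$ for some $t$. For this $t$, the map $g_t^n$ sends the critical point over $s_t-i$ to the critical point over $s_t$. These two points coincide in $M$.

\emph{Second perturbation: a tangency.} We may now assume that $f$ has a periodic point $p\in\cc_f$. Let $\Psi$ and $\gamma_p$ be as above. By Lemma~\ref{l.hit}, there is $z\notin\Sigma$ on $\gamma_p$ with an iterate in $\Omega_f$. The successive $\Psi$-preimages of $z$ on $\gamma_p$ converge to $p$, and they determine a backward $f$-orbit of $z$. Let $O\subset M$ be the compact set formed by the points of this backward orbit at negative times and by the orbit of $p$. No point of $O$ is mapped into $\Omega_f$, since neither $z$ nor $p$ belongs to $\Omega_f$. Hence $w\notin O$, and we apply Lemma~\ref{l.sweep} with the closure of $U$ disjoint from $O$.

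Then $p$ remains periodic and critical for $g_t$, and the corresponding map $\Psi_t$ equals $\Psi$ near $p$. So $(\Psi_t)_*\gamma_p=\gamma_p$ near $\theta_p$. By the horizontal expansion, the sequence $(\Psi_t^j)_*\gamma_p$ is eventually constant on each compact interval, uniformly in $t$. Its limit $\gamma_t$ is an unstable curve of $p$ for $g_t$, and depends continuously on $t$. It passes through $z$, because the backward orbit of $z$ has not been changed.

Choose an integer $i$ such that $S=[d(i+\frac18),d(i+\frac38)]$ lies in $[\Theta-2d,\Theta+2d]$. By \eqref{e.shape} and \eqref{e.drift}, we have $d^2\bar\gamma_t''\le-\alpha$ on $S$, while $d\bar\gamma_t'\ge\alpha$ at the left endpoint and $d\bar\gamma_t'\le-\alpha$ at the right one. As $y_t+2\bar\gamma_t$ is $C^2$-small, $y_t'$ has a unique zero $s_t$ in $S$, which is continuous in $t$. By Lemma~\ref{l.sweep}, $y_t(s_t)=0$ for some $t$. Since $\bar\gamma_t$ is an unstable curve of $g_t^n(p)$, this map $g_t$ has a critical tangency.
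\end{proof}

\subsection{Concentration of the SRB measure}

From here on, constants may depend on $f$.

\begin{Lemma}\label{l.mass}
Let $p$ be a periodic point whose orbit meets $\cc_f$, let $\gamma_p$ be an unstable curve of $p$, and let $\sigma>0$. There are $\ve\in(0,1)$ and $c>0$ such that
\[
\mu_f\{(\theta,x):\theta\in\omega,\ |x-\gamma_p(\theta)|\le\delta\}\ge c\,|\omega|\,\delta^\sigma
\]
for every closed interval $\omega\subset\omega_0=[\theta_p-\ve,\theta_p+\ve]$ and every $\delta=\ve^{k/2}$, $k\ge1$.
\end{Lemma}

\begin{proof}
Let $\ve$ be small, and let $\gamma$ be an admissible curve with $|\gamma(\theta_p)-x_p|\le\ve^{3/2}$. Then $D(\gamma):=\sup_{\omega_0}|\gamma-\gamma_p|\le\ve$. For $0\le s\le1$ put $\gamma^s=(1-s)\gamma_p+s\gamma$ and $G^s(\theta)=\pi_1\Psi(\theta,\gamma^s(\theta))$. Since $|G^s(\theta_p)-\theta_p|\le C\ve^{3/2}\le\ve$ and $(G^s)'\ge2$, we have $G^s(\omega_0)\supset\omega_0$. Differentiating the identity that defines $\Psi_*\gamma^s$, we get
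\[
\big(\partial_s\Psi_*\gamma^s\big)(G^s(\theta))=\frac{\det D\Psi(\theta,\gamma^s(\theta))}{(G^s)'(\theta)}\,(\gamma-\gamma_p)(\theta).
\]
As $\det D\Psi(p)=0$, this gives $D(\Psi_*\gamma)\le C\ve D(\gamma)\le\ve^{1/2}D(\gamma)\le\ve^{3/2}$. So the argument can be repeated, and $D(\Psi^k_*\gamma)\le\ve^{k/2}=\delta$. Let $A$ be the closed set in the statement. We conclude that $\Psi^k$ maps into $A$ the part of $\gamma$ over a subinterval of $\omega_0$ of length at least $(d+1)^{-\ell k}|\omega|$.

Let $B$ be the open ball of radius $\ve^{3/2}/2$ around $p$. The above applies to every admissible curve meeting $B$. By Lemma~\ref{l.hit} and the invariance of the support, $\mu_f(B)>0$. Let $\nu_n$ be the image under $f^n$ of Lebesgue measure on the circle $x=0$. Over $\omega_0$, it is a sum of $d^n$ measures carried by admissible curves. By \eqref{e.dist}, each of them has a density which is constant up to a bounded factor. Summing over the curves that meet $B$, we obtain
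\[
\nu_{n+\ell k}(A)\ge c\,(d+1)^{-\ell k}|\omega|\,\nu_n(B).
\]
By Proposition~\ref{p.gap}, $\nu_n\to\mu_f$ weakly. Since $A$ is closed and $B$ is open, it follows that $\mu_f(A)\ge c(d+1)^{-\ell k}|\omega|\mu_f(B)$. It remains to take $\ve$ so small that $\ve^{\sigma/2}\le(d+1)^{-\ell}$.
\end{proof}

\begin{Remark}\label{r.Lp}
Take $\omega=\omega_0$ and apply H\"older's inequality. We see that, for the dense set of Viana maps with a periodic critical point, the density of $\mu_f$ belongs to no Lebesgue space with exponent larger than $1$.
\end{Remark}

The concentration of mass makes a logarithmic potential irregular. The relation between these two properties is classical; it is used, for instance, in the study of the Thouless formula \cite{CS}.

\begin{Lemma}\label{l.potential}
Let $f$ have a critical tangency, and put $\Pi(t)=\int\log|J_f-t|\,d\mu_f$. For every $\sigma\in(0,1/2)$ there are arbitrarily small $t\ne0$ with $|\Pi(t)-\Pi(0)|\ge|t|^{1/2+\sigma}$.
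\end{Lemma}

\begin{proof}
Apply Lemma~\ref{l.mass} with $\sigma/2$. For some $j$, the point of tangency is the image under $\Psi^j$ of a point $(\theta',\gamma_p(\theta'))$ with $\theta'$ in the interior of $\omega_0$. Along $\gamma_p$, the function $J_f\circ f^{\ell j}$ has a multiple zero at $\theta'$. So it is bounded by $C\delta$ where $|\theta-\theta'|\le\delta^{1/2}$ and $|x-\gamma_p(\theta)|\le\delta$. By the invariance of $\mu_f$, there are arbitrarily small $\delta$ with
\begin{equation}\label{e.lower}
\mu_f\{|J_f|\le C\delta\}\ge c\,\delta^{1/2+\sigma/2}.
\end{equation}

Suppose that the lemma is false. By \eqref{e.strip} the function $\Pi$ is locally bounded, and it grows logarithmically. Hence $|\Pi(t)-\Pi(0)|\le C|t|^{1/2+\sigma}$ for all real $t$. The Poisson integral of $t\mapsto\log|y-t|$ at the point $i\delta$ is $\frac12\log(y^2+\delta^2)$. Therefore, for all $\delta>0$,
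\[
\frac12\int\log\Big(1+\frac{\delta^2}{J_f^2}\Big)d\mu_f=\frac1\pi\int_\RR\big(\Pi(t)-\Pi(0)\big)\frac{\delta\,dt}{t^2+\delta^2}\le C\delta^{1/2+\sigma}.
\]
The left side is at least $\frac12(\log2)\,\mu_f\{|J_f|\le\delta\}$, which contradicts \eqref{e.lower}.
\end{proof}

\subsection{Variation of the entropy}

It remains to realize $\Pi(t)-\Pi(0)$ as a change of entropy. For this we shift the critical curve by an amount of order $t$, by a perturbation whose $C^0$ norm is much smaller than $t$.

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
Let $f\in\cv$ be a $C^\infty$ map with a critical tangency. For $g=f+(0,v)$ we have $J_g=J_f+Yv$, where
\[
Y=\frac1d\big(\partial_\theta(\pi_1f)\,\partial_x-\partial_x(\pi_1f)\,\partial_\theta\big).
\]
This vector field is close to $\partial_x$, hence transverse to $\cc_f$. Its flow defines a smooth function $s$ near $\cc_f$ with $s=0$ on $\cc_f$ and $Ys=1$. Take a smooth function $\chi$ supported in $[-2,2]$ and equal to the identity on $[-1,1]$.

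Fix $0<\sigma<1/(10r)$. For small $t$ as in Lemma~\ref{l.potential}, put
\[
\ve=|t|^{4\sigma},\qquad g=f+\big(0,\,-t\ve\chi(s/\ve)\big).
\]
Then $\|g-f\|_{C^j}\le C|t|\ve^{1-j}$ for $0\le j\le r$; in particular $g\in\cv$. On $\{|s|\le\ve\}$ we have $J_g=J_f-t$. On the rest of $M$ we have $|J_f|\ge c\ve$, while $J_g$ and $J_f-t$ both differ from $J_f$ by $O(|t|)$. Thus
\[
\int\log\Big|\frac{J_g}{J_f}\Big|\,d\mu_f=\Pi(t)-\Pi(0)+O(|t|/\ve).
\]
By Proposition~\ref{p.entropy}, the difference between $h(g)-h(f)$ and $\Pi(t)-\Pi(0)$ is at most
\[
C\big(|t|^{1-4\sigma}+|t|^{1/2+2\sigma}+|t|^{\frac9{10}(1-16\sigma)}\big)\le C|t|^{1/2+2\sigma}.
\]
So, for a sequence of values of $t$ tending to zero,
\[
|h(g)-h(f)|\ge\tfrac12|t|^{1/2+\sigma}\quad\text{and}\quad\|g-f\|_{C^r}\le C|t|^{1-4r\sigma}.
\]
As $\sigma$ is arbitrarily small, $f$ satisfies \eqref{e.sharp}. By Proposition~\ref{p.dense}, \eqref{e.sharp} holds on a dense subset of $\cv$.

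For $j\ge1$, let $E_j$ be the set of $f\in\cv$ such that $|h(g)-h(f)|\le j\|g-f\|_{C^r}^{1/2+1/j}$ for all $g\in\cv$. It is closed because $h$ is continuous, and it is nowhere dense by what we have just proved. Since $h$ is bounded, every map for which \eqref{e.sharp} fails belongs to some $E_j$. Hence \eqref{e.sharp} holds on a residual set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.curve}]
We use a standard way of joining a sequence of segments into a smooth curve; compare \cite{KM}. By Theorem~\ref{t.sharp}, for each $j$ there are $g_j,\tilde g_j\in\cv$ with
\[
\|g_j-f\|_{C^r}\le2^{-j},\qquad0<s_j:=\|\tilde g_j-g_j\|_{C^r}\le2^{-j^2},\qquad|h(\tilde g_j)-h(g_j)|\ge s_j^{1/2+1/j}.
\]
Take a bump function $\chi$ supported in $[-1,1]$ and equal to $1$ near $0$. For large $j_0$, put
\[
f_t=f+\sum_{j\ge j_0}\chi\big(10j^2(t-\tfrac1j)\big)\Big(g_j-f+\big(t-\tfrac1j\big)\frac{\tilde g_j-g_j}{2^js_j}\Big).
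\]
The summands have disjoint supports in $t$, and the $k$-th derivative of the $j$-th one has $C^r$ norm $O(j^{2k}2^{-j})$. So this is a $C^\infty$ curve in $\cv$ with $f_0=f$. It passes through $g_j$ at $t=1/j$ and through $\tilde g_j$ at $t=1/j+2^js_j$. Since $2^js_j\le s_j^{1-1/j}$, the result follows.
\end{proof}

\end{document}
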